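\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{subsection}
\newcommand{\sw}{\operatorname{sw}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\sL}{\mathcal L}
\newcommand{\sO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title[Turning points of $\ell$-adic sheaves]{Resolution of turning points for $\ell$-adic sheaves in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the \'etale counterpart of the Kedlaya--Mochizuki theorem, in every dimension and rank, when the characteristic is large compared with the rank and the Swan conductors. After blow-ups with centres in the boundary, a lisse sheaf is locally a sum of Artin--Schreier sheaves tensored with tame ones. The blow-ups and the Artin--Schreier functions come from one family of finite type over $\Z$.
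\end{abstract}
\maketitle

\centerline{Table of contents}
\medskip

\hskip 2cm 1. Introduction

\hskip 2cm 2. Exponents and the Milnor fibre

\hskip 2cm 3. Passage to characteristic zero

\hskip 2cm 4. Convexity

\hskip 2cm 5. Centres and radii of discs

\hskip 2cm 6. The blow-ups

\section{Introduction}

\subsection{}
We begin with the picture in characteristic 0. By the Levelt--Turrittin theorem, a connection on a formal punctured disc splits, after extracting a root of the parameter, into pieces $e^\varphi\otimes(\text{regular singular})$. In higher dimension such a splitting exists at the generic points of the boundary, and it can fail along a smaller set, the \emph{turning points}. Kedlaya \cite{Ke1,Ke2} and Mochizuki \cite{M1} proved that turning points can be removed by blowing up. Much of the theory of irregular connections in several variables rests on this theorem, including the boundedness results of \cite{HT,M2}.

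\subsection{}
Irregular singularities are expected to mirror wild ramification. This analogy is the premise of the article \cite{BBE} of Beilinson, Bloch and Esnault. They wish for a geometric theory of $\ell$-adic $\varepsilon$-factors and construct one for connections, which they compute by reduction to a local normal form. Among their questions (\cite{BBE} 1.7) are a microlocal version, a version in higher dimension, and the case of families whose irregularity jumps.

On the \'etale side the normal form itself is missing as soon as the dimension exceeds 1. Abbes and Saito \cite{AS2} expect that every lisse sheaf becomes \emph{clean} after blowing up the boundary. Cleanliness is the hypothesis under which ramification is controlled by the generic points of the boundary \cite{Ka3,S}. Kato \cite{Ka3} proved the expectation for sheaves of rank 1 on surfaces. In \cite{AS2} a weaker property is obtained in general, assuming a strong form of resolution of singularities.

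\subsection{}
In this article we show that in large characteristic the analogy is exact at the level of local structure: the full normal form of Kedlaya and Mochizuki holds for $\ell$-adic sheaves.

Let $k$ be an algebraically closed field of characteristic $p\neq\ell$. The coefficient ring $\Lambda$ is the ring of integers of a finite extension of $\Q_\ell(\mu_p)$, or a nonzero quotient of it. Lisse sheaves have free stalks. Fix a nontrivial character $\mathbb F_p\to\Lambda^\times$, and write $\sL_\varphi$ for the Artin--Schreier sheaf of a function $\varphi$. The Swan conductor $\sw$ along a divisor is the logarithmic one of Abbes and Saito.

Let $Y$ be smooth with a simple normal crossings (snc) divisor $D$. A \emph{chart} is obtained from an \'etale open of $Y$ by extracting roots, of invertible order, of equations of the components of $D$. A \emph{good system} on a chart is a finite set $\Phi$ of functions with poles along the boundary such that
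\begin{itemize}
\item the difference of any two is regular, or is a unit divided by a monomial in the boundary coordinates;
\item the polar divisors of these differences are totally ordered.
\end{itemize}
We say that $\Phi$ \emph{decomposes} a lisse sheaf $F$ on $Y\smallsetminus D$ at a point of the chart if, on the strict localization at that point,
\begin{equation}
F\simeq\bigoplus_{\varphi\in\Phi}\sL_\varphi\otimes T_\varphi,\qquad T_\varphi\text{ tame (possibly zero)}.
\end{equation}

Let $\mathcal X\to S$ be a smooth projective morphism of schemes of finite type over $\Z$, with geometrically connected fibres, and let $\mathcal D$ be a relative snc divisor. A \emph{family of models} consists of the following data:
\begin{itemize}
\item an $S$-scheme $S'$ of finite type;
\item a composition $\mathcal Y\to\mathcal X_{S'}$ of blow-ups whose centres are smooth over $S'$, lie over $\mathcal D$, and have normal crossings with the boundary;
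\item finitely many charts covering $\mathcal Y$, each with a good system containing 0.
\end{itemize}

\medskip
{\bf Theorem.} \emph{Given $(\mathcal X,\mathcal D)$ and integers $r,m$, there are a number $p_0$ and a family of models with the following property. Let $s\in S(k)$, where $k$ has characteristic $p>p_0$. Let $F$ be a lisse sheaf of rank $r$ on $\mathcal X_s\smallsetminus\mathcal D_s$ with $\sw\le m$ along each component of $\mathcal D_s$. Then there is $s'\in S'(k)$ over $s$ such that, on each chart of $\mathcal Y_{s'}$, the given system decomposes $F$ at every point.}
\medskip

Neither $p_0$ nor the family depends on $\ell$, $\Lambda$ or $F$. We do not assume that $F$ lifts to characteristic 0, is of geometric origin, or is defined over a finite field.

Some condition on $p$ is necessary for (1.3.1). Already on a curve, it fails for a rank $p$ sheaf that is irreducible under wild inertia, and for a totally ramified character of order $p^2$.

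\subsection{Corollary}
\emph{After enlarging $p_0$, the following hold for every $F$ as in the theorem.}

(i) \emph{$F$ is clean on $\mathcal Y_{s'}$. So the expectation of Abbes and Saito is true for $p>p_0$.}

(ii) \emph{$F$ becomes tame at all divisorial valuations over a Galois extension of the function field whose group is an extension of a group of order at most $p_0$ by $(\Z/p)^b$, with $b\le p_0$.}

(iii) \emph{If $\Lambda$ is a finite field, the singular support of the extension of $F$ by zero to $\mathcal X_s$ is a union of conormal varieties.}

\medskip
Statement (iii) is the \'etale form of the Lagrangian property of characteristic varieties of holonomic $\mathcal D$-modules. It is false without a condition on $p$, as Deligne showed; see the introduction of \cite{B}.

\subsection{}
The proof goes as follows. Kato's formula for nearby cycles on a relative curve gives inequalities for the leading coefficients of the functions $\varphi$ at the generic points of the boundary. It also gives a criterion for (1.3.1) that involves only points of codimension 2.

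We then let $p\to\infty$ along an ultrafilter. The variety now lives in characteristic 0, where we may blow up freely. The sheaf leaves behind a set of \emph{exponents} $\varphi$ at each divisorial valuation, and we must show that finitely many algebraic functions account for all of them.

For this we fibre the variety into lines. On each non-archimedean line the ramification is carried by a finite tree of discs. The difficulty is to prove that the centres of these discs are given by finitely many algebraic functions on the base. We find them by Newton's method, starting from exponents that are known by induction on the dimension.

\subsection{}
Several ideas come from Kedlaya \cite{Ke1,Ke2}: a numerical criterion involving $\End F$, convexity on spaces of valuations, and the reduction to discs. The functions $\sigma_j$ of 5.3 imitate the subsidiary radii of \cite{KX}. In those works convexity, and the control of nested discs with empty intersection, are read off from the coefficients of a differential operator. A lisse sheaf has no such coefficients, and sections 2, 4 and 5 supply a substitute. The use of highly ramified Kummer covers in 2.3 to remove an error term is an idea of Saito, used by Hu \cite{H2}.

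\subsection{}
We do not compute $p_0$, we say nothing about $p\le p_0$, and we do not construct $\varepsilon$-factors. Three questions remain.

(a) Can $p_0$ be made explicit?

(b) Is there a flat connection in characteristic 0 with the same good systems and the same monodromy group as $F$?

(c) Do the residue formulas of \cite{BBE}, applied to the systems $\Phi$, lead to a product formula for the determinant of the cohomology of $F$ in every dimension?

\subsection{}
Section 2 takes place in a fixed characteristic. Section 3 transfers its results to the ultraproduct, and section 4 puts them in numerical form. Section 5 contains the finiteness theorem. In section 6 we move the centres of the blow-ups into the boundary and deduce 1.3 and 1.4.

\section{Exponents and the Milnor fibre}

In this section $k$ has characteristic $p$. We take $\Lambda$ finite, and $\dim$ means length divided by the length of $\Lambda$. The $\ell$-adic case follows by applying the arguments to all finite quotients of $\Lambda$.

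\subsection{Exponents}
Let $L$ be a henselian discretely valued field over $k$ with wild inertia group $P$, and let $V$ be a Galois module of rank $r$. Assume that $p>r$ and $p>r!\,\sw V$. Such inequalities are understood whenever we speak of exponents.

The irreducible representations of a $p$-group have dimensions that are powers of $p$. So $P$ acts on $V$ through characters, after enlarging $\Lambda$. They are all fixed by the Galois group of a tame extension $L'/L$ of degree dividing $r!$. The character of an isotypic component $V_\chi$ extends to that group: take the $(\operatorname{rk}V_\chi)$-th root of the $p$-primary part of $\det V_\chi$.

The extended character has Swan conductor less than $p$. By Kato's description of the conductor through Witt vectors (\cite{Ka2}; see \cite{AS1} for the comparison), it is represented by a Witt vector in which only the last component can have a pole. Hence $\chi$ is the character of $\sL_\varphi$ for some $\varphi\in L'$ whose pole has order less than $p$.

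The $r$ functions $\varphi$ so obtained, counted with multiplicity, are the \emph{exponents} of $V$. They are unique modulo integral elements, because a pole of $g^p-g$ has order at least $p$. Their pole orders, normalized on $L$, add up to $\sw V$. For a uniformizer $u$, a polar exponent has a leading term $cu^{-a}$, and we call $c$ its leading coefficient.

\subsection{Kato's formula}
Let $Z$ be the strict localization of a smooth variety at a point of codimension 2, with parameters $u,x$. Put $E=\{u=0\}$ and $E'=\{x=0\}$. Let $G$ be lisse of rank $R$ on $Z\smallsetminus(E\cup E')$. We use the following notation.
\begin{itemize}
\item $P$ is the wild inertia group along $E$, and $R_0=\dim G^P$.
\item $I$ is the inertia group along $E'$, and $\sw'$ is the Swan conductor there.
\item $\ord$ is the valuation on the function field of $E$ with $\ord x=1$, extended to its algebraic closure.
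\end{itemize}
Complete $u,x$ to a system of coordinates and extend scalars to the algebraic closure of the field generated by the other coordinates. This changes neither the \'etale site nor the exponents, so we may treat $Z$ as a surface germ.

Let $H$ be the module of sections of $G$ on the geometric generic fibre of the map $u$. It is stable under the fundamental group of $Z\smallsetminus(E\cup E')$. Suppose that each polar exponent along $E$ has the form
\begin{equation}
\kappa_j(u)+c_ju^{-a_j}+(\text{smaller poles}),\qquad a_j>0,\quad \partial_xc_j\ne0,
\end{equation}
with $\kappa_j$ an algebraic function of $u$. Then $c_j$ is not a $p$-th power, so the corresponding character stays ramified after any extension of the base trait. Hence $H\subset G^P$.

We use Kato's formula (\cite{Ka1} 6.7), in the form with refined Swan conductors given in \cite{H1}. It says that the nearby cycles of $G$, extended by zero, have Euler characteristic
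\[
R_0+b-\sum\ord(\partial_xc_j)-R-\sw'
\]
at the closed point. Here $b\ge0$ is the Swan conductor of the sheaf that $G^P$ induces on $E$ after base change. The nearby cycles live in degrees 0 and 1. Replacing extension by zero across $E'$ with the direct image, we get
\begin{equation}
R_0\ \ge\ \dim H\ \ge\ R_0-\sum\ord(\partial_xc_j)-R-\sw'+\dim G^I .
\end{equation}

\subsection{Lemma}
\emph{In} (a) \emph{and} (b), \emph{let $c_j$ be the leading coefficients of the polar exponents of $G$ along $E$.}

(a) \emph{One has $\sum\ord c_j\ge-\sw'$.}

(b) \emph{Suppose that all $\ord c_j\le0$, and that the nonzero numbers among the $-\ord c_j$ are exactly the orders of the poles of the exponents along $E'$. Then $G^P$ is stable under the fundamental group, and is tame along $E'$.}

(c) \emph{Suppose that $G$ is unramified along $E'$ and that all $R$ exponents along $E$ have the form} (2.2.1). \emph{Then $\sum\ord(\partial_xc_j)\ge0$.}

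\medskip
When the hypothesis of (b) holds we say that $G$ is \emph{monomial along $E$} at our point. At a point of $E$ through which no other boundary component passes, we take any auxiliary divisor for $E'$. The condition then says that the $c_j$ are units.

\begin{proof}
Part (c) is (2.2.2) with $R_0=\sw'=0$ and $\dim G^I=R$.

For (a) and (b), replace $u$ by $u(1+\lambda x)$ for a general $\lambda\in k$. The leading coefficients become $\tilde c_j=(1+\lambda x)^{a_j}c_j$. Since $a_j$ is prime to $p$,
\[
\ord(\partial_x\tilde c_j)=\min(\ord\partial_xc_j,\ \ord c_j).
\]
So (2.2.1) holds with $\kappa_j=0$, and (2.2.2) gives $\sum\ord c_j+\sw'\ge-R$. Apply this after extracting a $\nu$-th root of $x$, with $\nu$ prime to $p$. The left side is multiplied by $\nu$, and letting $\nu\to\infty$ gives (a).

For (b), let $R'$ be the number of polar exponents along $E'$. Extract a root of $x$ of order prime to $p$ so that $\dim G^I=R-R'$. If $\ord c_j<0$, this order is prime to $p$, so $\ord(\partial_x\tilde c_j)=\ord c_j-1$. Otherwise $\ord(\partial_x\tilde c_j)\le0$. Thus $-\sum\ord(\partial_x\tilde c_j)\ge\sw'+R'$, and (2.2.2) gives $H=G^P$.

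So $G^P$ is fixed by $I$ on the Kummer cover, and it is stable under the fundamental group of that cover. It is also stable under the decomposition group of $E$, which surjects onto the group of the cover. This proves (b).
\end{proof}

\subsection{Proposition}
\emph{Let $Z$ be the strict localization of a smooth variety at any point, let $D=\{z_1\cdots z_t=0\}$ be an snc divisor, and let $F$ be lisse of rank $r$ on $Z\smallsetminus D$. Suppose that $\End F$ is monomial along $E=\{z_1=0\}$ at every point of $E$ of codimension 2 in $Z$.}

\emph{Then, after extracting $r!$-th roots of the $z_a$, one has $F=\bigoplus\sL_{\varphi_j}\otimes T_j$ with $T_j$ tame and $\varphi_j\in\sO(Z)[1/z_1\cdots z_t]$. The poles of the $\varphi_j$ have order less than $p$. Each difference $\varphi_j-\varphi_l$ is regular, or is a unit divided by a monomial.}

\begin{proof}
Let $Z'$ be the normalization of $Z$ in a connected Galois cover trivializing $F$. It is local, normal and excellent. By Grothendieck's connectedness theorem (SGA 2 XIII 2.1), any two components of $\{z_1=0\}\subset Z'$ are joined by a chain of components in which neighbours meet in codimension 2 in $Z'$.

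The wild inertia groups of two neighbours are conjugate under the inertia group of their meeting point. By 2.3(b) they have the same invariants in $\End F$. So $\mathcal A=(\End F)^P$ is stable under $\pi=\pi_1(Z\smallsetminus D)$. By 2.3(b) again, $\mathcal A$ is tame along every component of $D$.

Let $\Pi\subset\pi$ be the closed normal subgroup generated by the wild inertia groups. By Abhyankar's lemma, $\pi/\Pi$ is the group of the Kummer tower. Now $\mathcal A=\prod\End F_j$, where the $F_j$ are the $P$-isotypic components. The group $\pi$ permutes the $F_j$, and $\Pi$ acts on each of them by a character with values in $\mu_p$.

After extracting $r!$-th roots, each $F_j$ is $\pi$-stable. Its character extends to $\pi$ by means of $\det F_j$, as in 2.1. The extension has order dividing $p$, because $\pi/\Pi$ has order prime to $p$. Since $Z\smallsetminus D$ is affine, it is the character of some $\sL_{\varphi_j}$.

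Suppose that the pole of $\varphi_j$ along some component exceeds that of the corresponding exponent. Then its order is divisible by $p$ and its leading coefficient is a $p$-th power. The $p$-th root is a regular function on the component divided by a monomial. Lift the root of the leading term to a function $g$ of this form, and subtract $g^p-g$. This lowers the pole in question and raises no other. So we may assume that the $\varphi_j$ are exponents along every component.

Let $\delta$ run through the differences, and let $E'$ be another component. If $\delta$ is polar along $E$, its leading coefficient has along $E\cap E'$ a pole of order at most that of $\delta$ along $E'$. By hypothesis the sums over $\delta$ of these two orders agree. So they agree for each such $\delta$, and the remaining $\delta$ have no pole along $E'$. Therefore a polar $\delta$, multiplied by the monomial of its polar divisor, restricts to a function on $E$ with no zeros in codimension 1. That product is a unit.
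\end{proof}

\section{Passage to characteristic zero}

We now let the characteristic tend to infinity. The point of this section is that the exponents at a given divisor have bounded degree.

\subsection{The setting}
Let $k_i$ be algebraically closed fields of characteristics $p_i\to\infty$. From now on $k$ is their ultraproduct for a non-principal ultrafilter, an algebraically closed field of characteristic 0.

A finite collection of $k$-varieties, morphisms and functions is defined over a finitely generated ring. So it has reductions over $k_i$ for almost all $i$, which we mark with the index $i$. A $k$-point is the same as a sequence of $k_i$-points, up to equality for almost all $i$. The reduction of a non-closed point is the generic point of the reduction of its closure.

A \emph{sheaf} on a $k$-variety $U$ is a sequence of lisse $\Lambda_i$-sheaves $F_i$ on $U_i$ of a common rank. Since we allow $U$ to shrink, we also speak of sheaves on its function field $K$. We call $F$ \emph{moderate} if, for each divisorial valuation $v$ of $K$, the number $\sw_{v_i}F_i$ is the same for almost all $i$.

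Finite extensions of $K$ have tame reductions at $v_i$. Hence moderate sheaves are stable under pull-back and direct image for such extensions. They are also stable under tensor operations, and $\sL_\varphi$ is moderate for $\varphi\in K$.

A \emph{divisorial valuation} of $\bar K$ is a $\Q$-valued valuation whose restriction to $K$ is divisorial. Elements of $\bar K$ are \emph{exponents} of $F$ at $v$ if their reductions are exponents of $F_i$ for almost all $i$. They are unique modulo $\sO_v$, and therefore compatible with the Galois action.

\subsection{Proposition}
\emph{A moderate sheaf has exponents at every divisorial valuation.}

\begin{proof}
Extend the $v_i$ to the algebraic closures of the $K_i$, and let $\Omega\supset\bar K$ be the ultraproduct of these valued fields. By Galois conjugation it is enough to treat the induced valuation $v$ on $\bar K$. The exponents of the $F_i$ give elements $\varphi_1,\dots,\varphi_r\in\Omega$, and we must approximate them by elements of $\bar K$.

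After extracting an $r!$-th root of a uniformizer, the $\varphi_j$ lie in unramified extensions. Let $a>0$ be the pole order of $\varphi_1$. It suffices to show that its leading coefficient is algebraic over the residue field of $v$ on $K$. Indeed, we can then lift the leading term to an element $h$ of an unramified extension of $K$, twist by $\sL_{-h}$, and induct on $a$.

Choose a smooth projective model with an snc divisor, off which $F$ is lisse, such that $v$ is the order along a component $E$. We may assume that this divisor contains the zeros and poles of a uniformizer $u$. For $\lambda\in k$, let $N_\lambda$ be the product of the leading coefficients of the polar exponents of $F\otimes\sL_{-\lambda u^{-a}}$. It is a sequence of rational functions on the $E_i$.

By 2.3(a), these functions have poles only along the other components, of bounded order. So they are sections of the reductions of one line bundle on the projective variety $E$, and $N_\lambda\in k(E)$.

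For all but finitely many $\lambda$ we have $N_\lambda=C\prod(c_j-\lambda)$. Here the $c_j$ are the coefficients of $u^{-a}$ in the exponents of pole order at most $a$, and $C\ne0$ is independent of $\lambda$. By interpolation this polynomial in $\lambda$ has coefficients in $k(E)$. So $c_1$ is algebraic over $k(E)$.
\end{proof}

\subsection{Proposition}
\emph{Let $Y$ be a smooth $k$-variety with an snc divisor $D$, let $F$ be a moderate sheaf on $Y\smallsetminus D$, and let $y$ be a point of a component $E$. Suppose that $\End F$ is monomial along $E$ at all points of $E$ of codimension 2 in $Y$ that specialize to $y$.}

\emph{Then there are functions $\varphi_j$ on a chart at $y$, defined over $k$, whose reductions decompose $F_i$ at $y_i$ for almost all $i$. Their differences are regular, or are units divided by monomials.}

\begin{proof}
By 3.2 the leading coefficients along $E$ are algebraic over $k(E)$. The zeros and poles of their reductions are the reductions of their zeros and poles. So 2.4 applies at $y_i$ for almost all $i$, and gives sequences of functions. We have to descend them to $k$, modulo regular functions.

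Let $\varphi$ be one of these sequences, with polar divisor that of a monomial $z^{-a}$, and let $E_1$ be a polar component. The restriction $c$ of $z^a\varphi$ to $E_1$ is a sequence of elements of the strict henselizations of the $E_{1,i}$ at $y_i$. By 3.2, $c$ is algebraic over $k(E_1)$.

The normalization of $E_1$ in $k(E_1)(c)$ then has reductions that are \'etale at distinguished points over $y_i$. There are only finitely many points over $y$, so these are the reductions of one point, at which the normalization is \'etale. Thus $c$ lies in the strict henselization of $E_1$ at $y$.

Lift $c$ to a function $\tilde c$ on a chart, and subtract $z^{-a}\tilde c$ from $\varphi$. The polar divisor decreases. Along each component the remainder is still congruent to an element of $\bar K$, so we can repeat until no pole is left.
\end{proof}

In this situation the $\varphi_j$ are exponents of $F$ at every divisorial valuation centred at $y$ or at a generization of $y$, because tame sheaves pull back to tame sheaves.

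\section{Convexity}

Here we turn the condition of 3.3 into a condition on pole orders alone.

\subsection{Notation}
Let $G$ be moderate of rank $R$. Write
\[
e_1(v)\ge\dots\ge e_R(v)\ge0
\]
for the numbers $\max(0,-v(\delta))$, where $\delta$ runs through the exponents of $G$ at $v$. Put $f_j=e_1+\dots+e_j$ and $e_{R+1}=0$. We call $j$ a \emph{break} at $v$ if $e_j(v)>e_{j+1}(v)$. For a break $j$, let $N_j$ be the product of the leading terms of the first $j$ exponents. It is Galois invariant.

Suppose that $j$ lies between consecutive breaks $j^-<j^+$ at $v$, where we allow $j^-=0$. Write $j=\theta j^-+(1-\theta)j^+$. Then
\begin{equation}
f_j\ge\theta f_{j^-}+(1-\theta)f_{j^+}\quad\text{everywhere, with equality at }v.
\end{equation}
Beyond the last break $j^-$, we use $f_j\ge f_{j^-}$ in the same way.

A \emph{corner} is a point of codimension 2 on a smooth model of a finite extension of $K$, with parameters $u,x$ such that $G$ is lisse off $ux=0$ near that point. We keep the notation $E,E',\ord$ of 2.2. The rational monomial valuations in $u,x$ form a cone spanned by $E$ and $E'$. Any two rays of this cone span the cone of a corner on a toric Kummer cover.

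\subsection{Lemma}
(i) \emph{If $j$ is a break along $E$, then $\ord N_j\ge-f_j(E')$.}

(ii) \emph{On the cone of a corner, each $f_j$ is convex and is the maximum of finitely many linear forms with coefficients in $\frac1{R!}\Z$.}

(iii) \emph{Let $G=\End F$, and suppose that all $e_j$ are linear on the cone. Then $G$ is monomial along whichever of $E,E'$ carries more polar exponents. Hence $F$ is decomposed at the corner by a good system.}

\begin{proof}
(i) Let $g$ be a monomial with rational exponents. Choose its pole order along $E$ strictly between $e_{j+1}(E)$ and $e_j(E)$, and its pole order along $E'$ equal to $t=e_j(E')$. Along $E$, the product of the leading terms for $G\otimes\sL_g$ is $N_jg^{R-j}$. Along $E'$, its Swan conductor is at most $f_j(E')+(R-j)t$. Apply 2.3(a).

(ii) Let $v$ be an interior rational point and $j$ a break at $v$. Apply (i) at the points of the exceptional curve of $v$ other than its two ends. This shows that $N_j$ is a Laurent polynomial in $u,x$, with coefficients in the residue field of the corner. Now apply (i) to the corner spanned by $v$ and another rational point $v'$. It shows that every monomial $g$ of $N_j$ satisfies
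\[
-v'(g)\le f_j(v'),\qquad\text{with equality for }v'=v.
\]
If $v$ is an edge of the cone, (i) gives such a monomial directly.

By (4.1.1), every $f_j$ therefore has a supporting linear form with coefficients in $\frac1{R!}\Z$ at each rational point. The forms at the two edges bound the slopes of all the others, so only finitely many forms occur.

(iii) Fix an interior rational point $v$ and an index $j$ with $e_j(v)>0$. The $e_l$ that equal $e_j$ at $v$ equal it identically, since they are linear and ordered. Let $j^-$ be the last break before them, and let $g$ be the monomial whose pole order is the linear form $e_j$.

For general $\lambda\in k$, the Swan conductor of $G\otimes\sL_{-\lambda g}$ is at most the linear function $\sum_l\max(e_l,e_j)$, with equality at $v$. By the proof of (ii), the product of its leading terms at $v$ is a single monomial, whose pole order is this linear function. For the same reason $N_{j^-}$ is a single monomial, with pole order $f_{j^-}$.

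Let $c_lg$ be the leading terms of the exponents of pole order $e_j(v)$. Dividing, we find that $\prod(c_l-\lambda)$ is constant on the exceptional curve. This holds for general $\lambda$, so the $c_l$ are constant.

Thus $G$ is monomial along $v$ at the corner spanned by $v$ and $E$. By 3.3, the exponents of $G$ at that corner are regular or are units divided by monomials, and their pole orders are the forms $e_j$. So an exponent that is polar along $E$, with pole order $e_j$, has a leading coefficient of order $-e_j(E')$. The same holds with $E$ and $E'$ interchanged. This proves the first assertion. The second follows from 3.3; the polar divisors are ordered because the $e_j$ are.
\end{proof}

\subsection{Proposition}
\emph{Let $k\subset k_0\subset K$, let $Y$ be a smooth model of $K$ over $k_0$, and let $F$ be moderate and lisse off an snc divisor $D$. Suppose there is a finite set of $\Q$-divisors supported on $D$, any two of which are comparable near each point, with the following property: for each divisorial $v$ centred on $Y$, each number $e_j(v)$ for $\End F$ is the value of $v$ on one of these divisors.}

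\emph{Then $Y$ is covered by finitely many charts, each carrying a good system that decomposes $F$ at every point of the chart.}

\begin{proof}
We regard $Y$ as the generic fibre of a $k$-variety. Consider a corner on $Y$, formed by two components of $D$, or by one component and an auxiliary divisor. On its cone, our divisors give linear forms, and two of them either coincide or differ throughout the interior. By 4.2(ii), $e_j$ is continuous, so it is one of these forms.

Given $y\in D$, choose a component through $y$ with the largest number of polar exponents. By 4.2(iii) and 3.3, $F$ is decomposed at $y$ by functions $\varphi_j$. The polar divisors of their differences are totally ordered, because they are so on every pair of components. Shrink the chart so that the system is good on it and every boundary component is irreducible and passes through $y$. The $\varphi_j$ are then exponents along every component. Points off $D$ need no argument.

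Let $y'$ be another boundary point of the chart, and let functions $\varphi'_j$ decompose $F$ there. Choose a component $E$ through $y'$ with the largest number of polar differences. Number the functions, with multiplicities, so that $\varphi'_j-\varphi_j$ has no pole along $E$.

Along another component $E'$ through $y'$, the function $\varphi'_j$ is congruent to some $\varphi_l$. Suppose that $\varphi_l-\varphi_j$ is polar along $E'$. By the total ordering and the choice of $E$, it is also polar along $E$. So its leading coefficient along $E'$ has a pole on $E\cap E'$. But this is also the leading coefficient of $\varphi'_j-\varphi_j$, which has no pole along $E$. This contradiction shows that $\varphi'_j-\varphi_j$ is regular. So the $\varphi_j$ decompose $F$ at $y'$.
\end{proof}

\section{Centres and radii of discs}

This section proves the finiteness needed to apply 4.3.

\subsection{Theorem}
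\emph{Let $F$ be a moderate sheaf on $K$ and let $k\subset k_0\subset K$. Let $\mathcal V$ be the set of divisorial valuations of $\bar K$ that are trivial on $k_0$.}

(i) \emph{There is a finite set of pairs $(q,g)\in\Q\times K^\times$ such that, for every $v\in\mathcal V$, each number $e_j(v)$ for $\End F$ equals $q\,v(g)$ for one of these pairs.}

(ii) \emph{There is a finite subset of $\bar K$ that contains a set of exponents of $F$ at every $v\in\mathcal V$.}

\medskip
Statement (i) implies (ii). Indeed, by Hironaka's theorem there is a smooth projective model over $k_0$ to which 4.3 applies. The functions on its charts, together with their conjugates, form the required set.

We argue by induction on the transcendence degree $n$ of $K/k_0$, the case $n=0$ being empty. So we assume (ii) in degree $n-1$, for all $K$, $k_0$ and $F$, and we prove (i) in degree $n$.

It is enough to find the functions $g$ in $\bar K^\times$, as one sees from the Newton polygons of their minimal polynomials. We may also replace $F$ by a direct image, whose exponents include those of $F$. So assume that $K=B(x)$ with $B\supset k_0$. Put $M=\bar B$ and $G=\End F$. Let $\Sigma\subset M$ be a finite set, with at least two elements, off which $F$ is lisse on the affine line over $M$.

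\subsection{The tree}
Let $w$ be a divisorial valuation of $M$, trivial on $k_0$, and write $|\cdot|=e^{-w}$. A \emph{disc} $D(a,\rho)$, with $a\in M$ and $\rho\in|M^\times|$, stands for its Gauss valuation on $M(x)$, or for an extension of it to $\bar K$. Every $v\in\mathcal V$ is either trivial on $M$ or is a disc for some $w$.

At a disc there is one outward direction, and there is one inward direction for each open residue disc. The \emph{ray} towards $a$ is $s\mapsto D(a,e^{-s})$, and slopes are taken with respect to $s$. Rays towards $\infty$ are defined using the coordinate $1/x$.

Two discs that bound an annulus free of $\Sigma$ are monomial valuations in $x-a$ and a uniformizer of $w$, so they span a corner. The same holds for a disc and the divisor $x=a$. Therefore 4.2 gives the following.

(a) Along a ray inside an open disc free of $\Sigma$, the function $f_j$ is convex, non-increasing and eventually constant. This is because $f_j$ vanishes on the divisor at the end of the ray.

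(b) The slopes of $f_j$ in all directions leaving a disc have a non-negative sum, and almost all of them vanish. Indeed, 4.2(iii) applies to a thin annulus in each direction $\tau$. So for a break $j$ the slope is $-\ord_\tau N_j$, and these numbers add up to zero. For other $j$, use (4.1.1) and (a).

(c) Along the ray towards a point of $\Sigma\cup\{\infty\}$, the final slope of $f_j$ is independent of $w$. On the last part of the ray, $f_j$ is bounded below by a linear function with this slope and with constant term $\log|\beta|$, where $\beta\in M^\times$ is independent of $w$. This is the supporting form at the divisor.

Let $\Gamma_w$ be the convex hull of $\Sigma\cup\{\infty\}$, together with all paths leaving it along which $\sum_jf_j$ strictly decreases. The $e_j$ are constant on each open disc complementary to $\Gamma_w$. The \emph{vertices} of $\Gamma_w$ are its branch points, its ends off the hull, and the points where some $f_j$ changes slope.

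By (a)--(c), all slopes lie in a finite subset of $\frac1{R!}\Z$ that is independent of $w$. So the number of vertices is bounded independently of $w$. By (a) and (b), at a vertex off the hull some $f_j$ changes slope along \emph{every} inward ray.

Each end off the hull is a disc. To see this, note that the radii along the path to it are bounded below, since $f_j\ge0$. An open subgroup of the decomposition group of $w$ fixes the end, and hence fixes each disc on the path. Averaging conjugates, we find a point in each of these discs that lies in one and the same discretely valued field. By discreteness, one of these points lies in all the discs. So the path is part of a ray, and 4.2(ii) applies.

On an edge $\rho'<|x-a'|<\rho$ of $\Gamma_w$, the sheaf $F$ is decomposed by a good system, by 4.2(iii). So the exponents of $G$ there are algebraic functions given by convergent Laurent series in a root of $x-a'$. Each is either bounded by 1 or dominated by a single monomial on the whole annulus. They are exponents at the two boundary discs as well. Monodromy around the annulus permutes them modulo functions bounded by 1. The same applies to any annulus free of $\Sigma$ on which the $e_j$ are linear.

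\subsection{Derivatives}
At a disc of radius $\rho$ one has $|dg/dx|\le|g|/\rho$ for all $g\in\bar K$. So the numbers
\[
\max\bigl(|d\delta/dx|,\ 1/\rho\bigr),
\]
where $\delta$ runs through the exponents of $G$, are well defined. Order them as $\sigma_1\ge\dots\ge\sigma_R$, and put $\sigma_{R+1}=1/\rho$. By 5.2, their logarithms are continuous and piecewise linear along rays. Their slopes lie in $\frac1{R!}\Z$, since there are only $R$ exponents for monodromy to permute.

\medskip
{\bf Lemma.} \emph{Along a ray inside an open disc free of $\Sigma$, the function $\log(\sigma_1\cdots\sigma_j)$ is convex and non-increasing on every interval where $\sigma_j>1/\rho$.}

\begin{proof}
Suppose first that $\sigma_j>\sigma_{j+1}$ at a disc. Choose $\xi\in M$ with $\sigma_{j+1}<|\xi|<\sigma_j$. Every exponent $\delta+\xi x$ of $G\otimes\sL_{\xi x}$ has derivative larger than $1/\rho$. After we subtract constant leading terms finitely many times, it takes the form (2.2.1), in a coordinate scaled to the disc.

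By 2.3(c), the product of the leading terms of the $j$ largest derivatives has no pole in any inward direction free of $\Sigma$. So all these inward slopes are at most 0. At a disc on our interval every inward direction is free of $\Sigma$, and the slopes in all directions add up to 0. This gives convexity.

For other $j$, convexity follows as in (4.1.1). On a linear piece, the slope is a convex combination of slopes already treated.
\end{proof}

Consider a ray entering an open disc $\tau$ free of $\Sigma$. Suppose that $\sigma_1,\dots,\sigma_{j-1}$ are constant just inside $\tau$. Using the lemma, induction on the index shows that each of them has the form $\max(\text{constant},1/\rho)$ on the entire ray, and that
\begin{equation}
\log\sigma_j=\max\bigl(\text{a convex non-increasing function},\ \log(1/\rho)\bigr).
\end{equation}
Here one uses that an interval on which $\sigma_j>1/\rho$ must begin at the boundary of $\tau$, because $1/\rho$ increases along the ray.

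\subsection{Fixed objects}
Now let $w$, and the objects attached to it, depend on an index running through a set equipped with an ultrafilter. All assertions are meant for almost all indices.

An element of $M$ or $\bar K$, or a slope, is \emph{fixed} if it is independent of the index. The number $\log|\beta|$ and the disc $D(a,|\beta|)$ are fixed if $a,\beta\in M$ are. Anything that ranges over a given finite set is fixed.

The induction hypothesis enters through the following fact.
\begin{equation}
\text{At a fixed disc, the exponents of $G$ can be chosen fixed.}
\end{equation}
Indeed, the Gauss valuation of $D(a,|\beta|)$ is trivial on $k_0((x-a)/\beta)$. So 5.1(ii) applies in degree $n-1$, after a finite extension of $K$.

It follows that $e_j$ and $\log\sigma_j$ take fixed values at a fixed disc. If $\sigma_j>1/\rho$ there, the slopes of $\log\sigma_j$ leaving the disc are bounded, since they are orders of leading terms of fixed algebraic functions.

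\subsection{Lemma}
\emph{Let $f$ be convex and piecewise linear on a piece of the ray towards a fixed point, beginning at a fixed disc. Suppose that its slopes lie in a given finite subset of $\frac1{R!}\Z$, and that it takes fixed values at fixed discs. Suppose also that one of the following holds:}
\begin{itemize}
\item \emph{the piece ends at a fixed disc;}
\item \emph{the piece is infinite, and $f$ is bounded below by a linear function $l$ with fixed coefficients whose slope is the final slope of $f$.}
\end{itemize}
\emph{Then every disc at which $f$ changes slope is fixed.}

\begin{proof}
In the infinite case, let $s_0$ be the initial parameter. The last change of slope occurs no later than $s_0+R!\,(f-l)(s_0)$, which is fixed. So we may assume that the piece is finite.

The tangent lines at the two ends are fixed. If they differ, they meet at a fixed parameter. Either this is the only change of slope, or it cuts the piece into two pieces, each with a smaller range of slopes. Induct on the range.
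\end{proof}

This applies to the $f_j$, by 5.2(a) and 5.2(c). It also applies to $\log\sigma_j$ in (5.3.1), with $l=\log(1/\rho)$.

\subsection{Lemma}
\emph{Let $\Delta=D(a',\rho)\supsetneq\Delta'=D(a',\rho')$ lie on a closed edge of $\Gamma_w$ not contained in the hull, with $\Delta$ fixed. Let $h$ be an algebraic function, analytic and invertible on the open annulus between them. Assume that:}
\begin{itemize}
\item \emph{$|h|$ is proportional to $|x-a'|^d$ for a fixed integer $d\ne0$;}
\item \emph{at each fixed disc $D(a',\rho_1)$ with $\rho'<\rho_1\le\rho$, there is a fixed $h_1\in\bar K$ with $|h_1/h-1|\le\rho'/\rho_1$.}
\end{itemize}
\emph{Then $\Delta'$ contains a fixed point of $M$.}

\begin{proof}
Put $t=\log(\rho/\rho')$. The \emph{depth} of $a\in M$ is $\log(\rho/|a-a'|)$. We need a fixed point of depth at least $t$.

(a) \emph{There is a fixed point of depth at least $\theta t$, with $\theta>0$ independent of the index.} Take $h_1$ for $\rho_1=\rho$, and a fixed nonzero polynomial $Q(x,y)=\sum Q_l(x)y^l$ with $Q(x,h_1)=0$. At the disc $D(a',\rho e^{-s})$, for $0\le s\le t$, put
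\[
\alpha(s)=\log|Q(x,h)|,\qquad\beta(s)=\max_l\log|Q_lh^l| .
\]
The function $\alpha$ is convex, $\alpha\le\beta$, and $\alpha(0)\le\beta(0)-t$. The function $\beta$ is Lipschitz, with a constant $C$ independent of the index. Hence
\[
\alpha(s)\le\beta(0)-t+(1+C)s\le\beta(s)-t+(1+2C)s .
\]
Put $\theta=1/(2+4C)$. Then $\alpha<\beta$ on $[\theta t,2\theta t)$. So two of the terms $Q_lh^l$ have equal absolute values on a subinterval. As $d\ne0$, some $|Q_l|$ is not constant there, and this $Q_l$ has a root of depth at least $\theta t$. The roots of the $Q_l$ are fixed.

(b) \emph{A fixed point $a$ of depth $s$, with $0<s<t$, yields one of depth at least $\min(2s,t)$.} The ray towards $a$ leaves $\Gamma_w$ at the disc of radius $\rho_1=\rho e^{-s}$. Some $f_j$ changes slope there, so this disc is fixed by 5.5. Take the corresponding $h_1$.

Write $h=\gamma(x-a')^d(1+\eta)$, where the Laurent series $\eta$ has no constant term and $|\eta|<1$ on the annulus. At radius $\rho_1$ we have
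\[
|\eta|\le\epsilon:=\max(\rho_1/\rho,\ \rho'/\rho_1).
\]
So $h_1$ also agrees with $\gamma(x-a')^d$ up to relative error $\epsilon$. Therefore the fixed function
\[
A=x-d\cdot\frac{h_1}{dh_1/dx}
\]
satisfies $|A-a'|\le\rho_1\epsilon$ at this disc.

Choose a fixed $b\in M$ with $|b|=\rho_1$, and a fixed nontrivial relation
\[
\sum_l P_l(A)\,\bigl((x-a)/b\bigr)^l=0,\qquad P_l\in M[y].
\]
Suppose that no nonzero $P_l$ has a root in $D(a',\rho_1\epsilon)$. Then $|P_l(A)/P_l(a')-1|<1$ for each of them. The relation is then impossible, because $(x-a)/b$ has transcendental residue. So some root lies in $D(a',\rho_1\epsilon)$. It is fixed, and its depth is at least $\min(2s,t)$.

Starting from (a), a bounded number of applications of (b) finishes the proof.
\end{proof}

\subsection{Proposition}
\emph{Every vertex of $\Gamma_w$ is fixed.}

\begin{proof}
The branch points of the hull are fixed. Its other vertices are points where some $f_j$ changes slope, so they are fixed by 5.5.

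Let $\Delta^*$ be a vertex off the hull. The path from the hull to $\Delta^*$ starts at a fixed disc. Suppose that we have reached a fixed disc $\Delta\ne\Delta^*$ on this path. We construct a fixed disc $\Delta'$ further along. There are two cases.

\emph{Case 1: just below $\Delta$, the first non-constant $\sigma_j$ exists and exceeds $1/\rho$.} By (5.3.1), $\log\sigma_j$ has a slope $-\mu<0$, and $\mu$ is fixed by 5.4. Let $\Delta'=D(a',\rho')$ be the first disc after $\Delta$ that is a vertex, or at which $\log\sigma_j$ changes slope.

Consider exponents on the annulus whose derivatives realize $\sigma_1,\dots,\sigma_j$ near $\Delta$. The logarithm of the absolute value of an analytic function is convex. So these derivatives have absolute values at least $\sigma_1,\dots,\sigma_j$ on the whole annulus, and hence exactly these values. Let $\delta$ be the last of these exponents. Then $d\delta/dx$ is invertible, and
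\[
|d\delta/dx|=\sigma_j\ge1/\rho'
\]
on the annulus.

Average $\delta$ over the subgroup of the monodromy that fixes it modulo functions bounded by 1. It then has at most $R$ conjugates. Let $h$ be the product of the derivatives of these conjugates. At a fixed disc of radius $\rho_1$, each factor is within $1/\rho_1$ of a fixed function, by (5.4.1). So $h$ satisfies the hypotheses of 5.6.

\emph{Case 2: otherwise.} By 5.3, every $\sigma_j$ has the form $\max(\text{constant},1/\rho)$ on the rest of the path. Let $\Delta'=D(a',\rho')$ be the next vertex. The first $e_j$ that is not constant on the annulus is decreasing. So there is an exponent $\delta$ dominated by a monomial in $x-a'$ of degree $\mu>0$, with $|\delta|>1$ on the annulus.

At radius $\rho_1$ we have $|d\delta/dx|=|\delta|/\rho_1>1/\rho_1$. So $|d\delta/dx|$ is constant, and $\mu=1$. Hence $|\delta|\ge\rho_1/\rho'$. Average $\delta$ as before, and let $h$ be the product of its conjugates. At a fixed disc each factor is within 1 of a fixed function, so $h$ again satisfies the hypotheses of 5.6.

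In both cases $\Delta'$ contains a fixed point $a$. Consider the ray towards $a$. If $\Delta'$ is a vertex, or if the ray leaves $\Gamma_w$ at $\Delta'$, then some $f_l$ changes slope at $\Delta'$. Otherwise we are in Case 1 and $\log\sigma_j$ does. So $\Delta'$ is fixed by 5.5.

The process stops. The number of vertices is bounded. Case 2, once reached, persists. In Case 1 the index $j$ never decreases, and $\mu$ never increases while $j$ stays the same. A step in Case 1 that does not end at a vertex either leads to Case 2, or raises $j$, or lowers $\mu\in\frac1{R!}\Z_{>0}$. So we reach $\Delta^*$ in finitely many steps.
\end{proof}

\subsection{End of the proof of 5.1}
Suppose that (i) fails for some $j$. Then there is an ultrafilter on $\mathcal V$ such that, for each pair $(q,g)\in\Q\times\bar K^\times$, one has $e_j(v)\ne q\,v(g)$ for almost all $v$.

Suppose that almost all $v$ are trivial on $M$. Then either $e_j(v)=0$, or $v$ is a multiple of the order of vanishing at a point of the finite set $\Sigma\cup\{\infty\}$. In both cases we get a contradiction.

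So almost all $v$ are discs. Use $v$ itself as the index in 5.4. By 5.7 the vertices are fixed, and so are the values of $e_j$ at them. The disc $v$ retracts to a vertex or to an interior point of an edge. Hence
\[
e_j(v)=-v(\beta)-\mu\,v(x-a)
\]
with $\beta$, $\mu$ and $a$ fixed, where $\mu=0$ in the case of a vertex. This is again a contradiction, with $g=\beta(x-a)^\mu$. \hfill$\square$

\section{The blow-ups}

It remains to put the centres inside the boundary and to return to characteristic $p$.

\subsection{The ultraproduct of counterexamples}
Up to isomorphism there are countably many families of models, and a finite disjoint union of families is again a family. Suppose that 1.3 is false. Then for each $i$ there is a pair $(s_i,F_i)$, in characteristic $p_i>i$, that is not decomposed by any fibre of the first $i$ families. The $s_i$ define a $k$-point of $S$. Let $(X,D)$ be its fibre, and let $F$ be the resulting sheaf.

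We use a theorem of Hu (\cite{H2}, sect.~6). For a smooth variety with an snc divisor, and a smooth modification of it with snc boundary that is an isomorphism off the divisor, the Swan divisor of the pull-back of a sheaf is at most the pull-back of the Swan divisor.

Every divisorial valuation centred on $D$ appears on such a modification. So $F$ is moderate. Moreover, for $G=\End(F\oplus\Lambda)$, of rank $R$, there is an integer $C$ such that
\begin{equation}
f_R(v)\le C\,v(D)
\end{equation}
for all divisorial $v$. Apply 5.1(i) to $F\oplus\Lambda$, with $k_0=k$.

\subsection{Centres in the boundary}
Cover $X$ by finitely many affine opens, each with \'etale coordinates $x_1,\dots,x_n$ and an equation $z$ of $D$. Let $v$ be centred in one of them. If $|z|_v=1$, then all $e_j(v)$ vanish. Otherwise put $b=2+R!\,C$ and $\rho=|z|_v^b$, and define $v'$ on regular functions by
\[
|g|_{v'}=\max_{l\ge0}\ |\partial_1^lg|_v\,\rho^l .
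\]

We claim that $e_j(v')=e_j(v)$. If $v$ is trivial on $k(x_2,\dots,x_n)$, it is the order along a component of $D$ on which $x_1$ is algebraic over the other coordinates, and $v'=v$. In general, if $v'\ne v$, then $v$ lies inside a disc of radius $\rho$ in the $x_1$-direction, and $v'$ is the Gauss valuation of that disc. Here we use that residue discs on an \'etale chart are ordinary discs.

The concentric open disc of radius $|z|_v$ does not meet $D$, so 5.2(a) holds on it. There $0\le f_j\le C\log|z|_v^{-1}$, by (6.1.1), and the nonzero slopes have absolute value at least $1/R!$. So $f_j$ is constant from radius $\rho$ onwards. This proves the claim.

Repeat this for all the coordinates. We obtain a divisorial valuation $v^\sharp$ with $e_j(v^\sharp)=e_j(v)$ and
\[
v^\sharp(g)=v(\mathfrak a_g),\qquad
\mathfrak a_g=\sum_\alpha z^{b|\alpha|}\,\partial^\alpha g\cdot\sO .
\]
For $g\ne0$, the ideal $\mathfrak a_g$ is the unit ideal off $D$, because we are in characteristic 0. Extend it to an ideal on $X$ with the same property.

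Apply 5.1(i) at $v^\sharp$, and write the functions occurring there as quotients of regular ones. We find that $e_j(v)$ is either 0 or one of finitely many expressions
\[
q\,\bigl(v(\mathfrak a_g)-v(\mathfrak a_h)\bigr).
\]
By Hironaka's theorem there is a sequence of blow-ups $Y\to X$, with smooth centres lying over $D$ and having normal crossings with the boundary, that makes all these ideals principal. By principalizing also suitable sums of products of them, we make the resulting $\Q$-divisors comparable near each point.

\subsection{Proof of Theorem 1.3}
By 4.3, $Y$ is covered by finitely many charts with good systems that decompose $F\oplus\Lambda$ at every point. We may take the function belonging to the summand $\Lambda$ to be 0.

For almost all $i$, the reductions of these systems decompose $F_i$ at every closed point, and hence at every point. Otherwise a choice of bad closed points would define a bad $k$-point.

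The blow-ups, charts and functions are defined over a finitely generated subring $A\subset k$. After localizing $A$, they form a family of models. The inclusion $A\subset k$ comes from homomorphisms $A\to k_i$ over $s_i$, for almost all $i$. So this one family decomposes almost all the $F_i$, contrary to 6.1. \hfill$\square$

\subsection{Proof of Corollary 1.4}
Take $p_0$ larger than all the pole orders and Kummer degrees that occur in the family.

(i) A polar $\varphi\in\Phi$ is a unit divided by a monomial whose nonzero exponents are prime to $p$. So $d\varphi$, divided by $\varphi$, is a logarithmic form that vanishes nowhere on the polar divisor. Thus $\sL_\varphi$ is clean. The sum of the terms of (1.3.1) with a given polar divisor is isoclinic, and it descends from the Kummer cover. Cleanliness can be checked on that cover \cite{AS2}.

(ii) Take the Galois closure of the function fields of the charts, which has bounded degree. Then adjoin roots of the equations $y^p-y=\varphi$, for all conjugates $\varphi$ of the functions in the systems. Every divisorial valuation has a centre on some chart, where (1.3.1) is now tame.

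(iii) Work at a point of a chart, with boundary coordinates $z_1,\dots,z_t$. Absorbing a root of the unit in $\varphi$ into one coordinate, we see that $\sL_\varphi\otimes T_\varphi$, extended by zero, is locally a pull-back under the smooth map $(z_1,\dots,z_t)$. So its singular support is conormal to the boundary strata.

This property is preserved by direct image under the Kummer cover. It also passes to perverse subobjects \cite{B}. So it holds for $F$, extended by zero to $\mathcal Y_{s'}$.

In characteristic 0 one can stratify $\mathcal Y$ and $\mathcal X$, refining the boundary strata, so that each stratum of the former maps smoothly to a stratum of the latter. By noetherian induction on $S'$, this is also possible in all fibres of large characteristic. The bound for singular supports under proper direct image then places the singular support on $\mathcal X_s$ inside the union of the conormal bundles of the strata. By Beilinson's theorem \cite{B}, all its components have dimension $\dim\mathcal X_s$. So it is a union of closures of some of these bundles. \hfill$\square$

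\end{document}
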